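\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{exa}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\interior}{int}

\title[A Lax-Wendroff theorem without convergence]{A Lax-Wendroff theorem without the convergence hypothesis for the multidimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lax-Wendroff theorem identifies the strong limit of a conservative scheme. In multidimensional gas dynamics there often seems to be no such limit. We remove the convergence hypothesis for the full Euler equations of an ideal gas in two or more space dimensions. If the solutions of a conservative, entropy dissipative scheme stay in a compact set of nonvacuum states, then their $L^1_{\rm loc}$ distance from exact, uniformly bounded entropy solutions with the same initial values tends to zero. This covers Godunov's scheme on unstructured quasiuniform grids. More generally, a bounded sequence has this property if and only if its residual tends to zero in $W^{-1,1}_{\rm loc}$. We also show that a bounded entropy solution exists whenever a bounded measure-valued one does. An example shows that dissipativity cannot be omitted.
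\end{abstract}

\maketitle

\section{Introduction}

We study the initial-value problem for the Euler equations in $d\geq2$ space dimensions,
\begin{equation}\label{euler}
\rho_t+\Div(\rho u)=0,\quad (\rho u)_t+\Div(\rho u\otimes u)+\nabla p=0,\quad E_t+\Div((E+p)u)=0,
\end{equation}
on $(0,T)\times\R^d$ with $T<\infty$. A \emph{state} $w=(\rho,u,p)$ consists of a density $\rho>0$, a velocity $u\in\R^d$ and a pressure $p>0$. The gas is ideal, with any adiabatic exponent $\gamma>1$. With $c_v=1/(\gamma-1)$ and $c_p=c_v+1$, its energy, temperature and entropy are
\[ E=\tfrac12\rho|u|^2+c_vp,\qquad \theta=p/\rho,\qquad S=\rho s,\quad s=c_v\log p-c_p\log\rho. \]
An \emph{entropy solution} is a weak solution of \eqref{euler} that also satisfies
\begin{equation}\label{entropy}
S_t+\Div(Su)\geq0.
\end{equation}

Suppose that the solutions $w^h$ of a conservative, consistent scheme with a discrete entropy inequality are bounded and converge almost everywhere. Then the limit is an entropy solution, by the theorem of Lax and Wendroff \cite{LW}. Elling \cite{E1} proved this for unstructured quasiuniform space-time grids; see \cite{GHL} for later work on general meshes.

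For \eqref{euler} the convergence hypothesis is a serious one. In the computations of \cite{E2} the apparent limit depends on the grid, and those of \cite{FKMT} show no sign of converging. Entropy solutions themselves are not unique \cite{DS2,FKKM}. Without the hypothesis, the known results say that the $w^h$ generate a measure-valued solution in the sense of DiPerna \cite{DP}; see \cite{FKMT,FLM}, and \cite{LY} for Godunov's scheme. The weak limit need not solve \eqref{euler}. Under an assumption near the boundary, it does so only if the convergence is strong \cite{FLSW}. These results leave open whether oscillating numerical solutions are related to any exact solution, and even whether an entropy solution exists.

We prove that \emph{bounded numerical solutions are close in $L^1_{\rm loc}$ to exact entropy solutions with the same initial values, whether or not they converge}. The exact solutions take values in a fixed compact set of states. The initial values need not be small or regular.

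The closest earlier results come from the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. For incompressible flow, Sz\'ekelyhidi and Wiedemann \cite{SW} approximate admissible measure-valued solutions by admissible weak solutions with nearby initial values. The recent preprint \cite{Inc} gives, for every $L^2$ datum, an incompressible solution whose total energy never exceeds the initial one. For isentropic flow, Chen, Vasseur and Yu \cite{CVY} and Boutros and Markfelder \cite{BM} start from generalized solutions and obtain exact ones for a dense set of data, in \cite{BM} with the local energy inequality. A density result for \eqref{euler} is in \cite{CF}. Our problem requires keeping the given datum, the local laws \eqref{euler}--\eqref{entropy} and an $L^\infty$ bound all at once. We do this with a duality argument and an exact reduction of mixtures of states to mixtures at constant pressure.

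Boundedness remains a hypothesis, as it is in \cite{LW,E1}. We obtain no rate, and we impose only the physical entropy inequality \eqref{entropy}. The exact solution depends on $h$, as it must if $(w^h)$ does not converge.

Section \ref{s:notation} states the assumptions and results and checks them for the standard schemes. The proofs are in Section \ref{s:proof}. Section \ref{s:counter} shows that some dissipation is needed, and Section \ref{s:appl} lists consequences.

\section{Notation and assumptions}\label{s:notation}

\subsection{Conventions}
We fix a compact set $P$ of states and measurable initial values $w_0:\R^d\to P$. From now on $y=(t,x)$, and $\nabla$ and $\Div$ refer to $y$. We write $A\lesssim B$ for $A\leq\mathrm{const}\cdot B$, and $c$ for small positive constants. Weak convergence means weak-$*$ convergence in $L^\infty$.

We use the \emph{minimax principle} in the following form. Consider a convex cone of continuous affine functions on a compact convex set. If each of them is $\leq0$ somewhere, then there is a point where all of them are $\leq0$.

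\subsection{States and fluxes}
Let $\V$ be the space of vectors $X=(\rho,m,\Pi,p,Q,S,J)$, where $\rho,p,S\in\R$, $m,Q,J\in\R^d$, and $\Pi$ is a symmetric $d\times d$ matrix. Put $E=\frac12\tr\Pi+c_vp$ and
\[ X(w)=\big(\rho,\rho u,\rho u\otimes u,p,(E+p)u,S,Su\big),\qquad
F(X)=\begin{pmatrix}\rho&m^T\\ m&\Pi+pI\\ E&Q^T\\ S&J^T\end{pmatrix}. \]
The $(d+3)\times(d+1)$ matrix $F(X)$ is linear in $X$. Its first column is $F_0(X)=(U,S)$, where $U=(\rho,m,E)$. We write $F(w)=F(X(w))$ and $\K(P)=\conv X(P)$. The last unit vector of $\R^{d+3}$ is $e_S$.

The entropy of a state is a function $\hat S(U)$ with negative definite Hessian. Define
\begin{gather*}
\Xi(w)=(-\hat S'(U),1)=\Big(c_p-s-\frac{|u|^2}{2\theta},\ \frac u\theta,\ -\frac1\theta,\ 1\Big),\\
\mathcal L_w(X)=\Xi(w)\cdot\big(F_0(w)-F_0(X)\big),\qquad D(X)=\hat S(U)-S.
\end{gather*}
The \emph{relative entropy} $\mathcal L_w$ is affine in $X$, and the \emph{defect} $D$ is concave. If $X$ is a convex combination of states, then $0\leq D(X)\leq\mathcal L_w(X)$ for every $w$, and $D(X)=0$ only if all states in the combination coincide. On compact sets of states,
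\begin{equation}\label{rel}
\mathcal L_w(X(w'))\geq c|w-w'|^2 .
\end{equation}

\subsection{Subsolutions and residuals}
A \emph{test function} is a map $\psi=(\psi_\rho,\psi_m,\psi_E,\psi_S)\in C_c^\infty([0,T)\times\R^d;\R^{d+3})$ with $\psi_S\geq0$. A bounded field $Z:(0,T)\times\R^d\to\V$ is a \emph{subsolution} if
\[ I_\psi(Z):=\int\nabla\psi:F(Z)\,dy+\int\psi(0,x)\cdot F_0(w_0)\,dx\leq0 \]
for all test functions. In the open slab this says that
\begin{equation}\label{lin}
\A Z:=\Div F(Z)=\sigma e_S\quad\text{for a measure }\sigma\geq0 .
\end{equation}
Conversely, a bounded field that satisfies \eqref{lin} and agrees with a subsolution for small $t$ is a subsolution.

A function $w$ with values in a compact set of states is an \emph{entropy solution with initial values $w_0$} if $X(w)$ is a subsolution. If $\nu_y$ is an entropy measure-valued solution \cite{DP,FKMT}, supported in $P$ and with initial values $\delta_{w_0}$, then $\int X\,d\nu_y$ is a subsolution with values in $\K(P)$.

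A sequence $(w^h)$ has \emph{vanishing residual} if, for every compact $\Theta\subset[0,T)\times\R^d$,
\begin{equation}\label{res}
\sup\{I_\psi(X(w^h)):\ \psi\text{ a test function},\ \supp\psi\subset\Theta,\ |\nabla\psi|\leq1\}\to0\quad(h\downarrow0).
\end{equation}

\subsection{Grids and numerical fluxes}\label{s:grids}
We use the quasiuniform grids of \cite{E1}. For each $h$, the half-space $[0,\infty)\times\R^d$ is divided into closed Lipschitz cells $C$ of diameter $\leq h$, volume $\geq ch^{d+1}$ and boundary measure $O(h^d)$. The outer normal is $n$. A \emph{grid function} $w^h$ has a constant value $w_C$ on each cell.

The numerical fluxes of mass, momentum, energy and entropy out of $C$ are given by a density $f_C:\partial C\to\R^{d+3}$. On a flat face this is the usual numerical flux divided by the area. For the cells contained in $\{t<T\}$ we require the following, uniformly in $h$ and $C$.
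\begin{enumerate}
\item \emph{Boundedness}: $f_C=O(1)$.
\item \emph{Conservation}: $f_C=-f_N$ on $C\cap N$.
\item \emph{Initial condition}: $f_C=-F_0(w_0)$ on $C\cap\{t=0\}$.
\item \emph{Balance and entropy inequality}: $\int_{\partial C}f_C=\sigma_Ce_S$ with $\sigma_C\geq0$.
\item \emph{Dissipativity}: there are a constant $b$ and, for each $\eps>0$, a constant $M_\eps$ such that
\begin{equation}\label{diss}
\int_{\partial C\cap\{t>0\}}|f_C-F(w_C)n|\leq\eps h^d+M_\eps\sum_{\dist(N,C)\leq bh}\sigma_N .
\end{equation}
\end{enumerate}
The last condition takes the place of consistency. It says that the numerical flux differs appreciably from the physical one only where the scheme produces entropy.

\subsection{Results}
There is a compact set $P'$ of states, depending only on $P$, $d$ and $\gamma$, for which the following three theorems hold.

\begin{thm}\label{t:lw}
Let $(w^h)$ be grid functions with values in $P$ that satisfy the five conditions of Section \ref{s:grids}. Then there are entropy solutions $\tilde w^h$ with values in $P'$ and initial values $w_0$ such that
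\[ w^h-\tilde w^h\to0\quad\text{in }L^1_{\rm loc}([0,T]\times\R^d). \]
\end{thm}

\begin{thm}\label{t:res}
Let $w^h:(0,T)\times\R^d\to P$ be any measurable functions. The conclusion of Theorem \ref{t:lw} holds if and only if $(w^h)$ has vanishing residual.
\end{thm}

\begin{thm}\label{t:weak}
Every subsolution with values in $\K(P)$ is the weak limit of a sequence $X(\tilde w^k)$, where the $\tilde w^k$ are entropy solutions with values in $P'$ and initial values $w_0$.
\end{thm}

\subsection{An example}\label{s:example}
Take a quasiuniform polyhedral mesh of $\R^d$ with cells $K,L$ and normals $\nu_{KL}$, and a time step $\Delta t\geq ch$. Let $f(w,w',\nu)=-f(w',w,-\nu)\in\R^{d+3}$ be a bounded two-point flux whose last component is the numerical entropy flux. For a constant $\alpha>0$, write
\[ f(w_K,w_L,\nu_{KL})-F(w_K)(0,\nu_{KL})=\alpha\,(a_L,j_L)\in\R^{d+2}\times\R . \]
Assume that $U_K-a_L$ lies in a fixed compact set of states and that
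\[ \pi_L:=\hat S(U_K-a_L)-\hat S(U_K)+j_L\geq0 . \]
This is the standard interface entropy inequality \cite{HLL,Bou}. For large $\alpha$ it holds for Godunov's flux, and for the Rusanov and HLL fluxes with valid bounds on the wave speeds.

Put $\lambda_L=\alpha\Delta t|K\cap L|/|K|$ and impose the CFL condition $\sum_L\lambda_L\leq\frac12$. The scheme starts from cell averages, and one step is
\[ U_K^+=\Big(1-\sum_L\lambda_L\Big)U_K+\sum_L\lambda_L(U_K-a_L). \]
Give the space-time cell $C$ over $K$ the value $w_K$. Its flux density is $f$ on the sides and $F_0(w_K^+)$ on the top face. Uniform concavity of $\hat S$ yields
\[ \sigma_C\geq|K|\sum_L\lambda_L\big(c|a_L|^2+\pi_L\big), \]
which is the weak $BV$ estimate of \cite{CMS}. In the first step, averaging the datum only increases $\sigma_C$. The left side of \eqref{diss} is $\lesssim|K|\sum_L\lambda_L(|a_L|+\pi_L)$, so \eqref{diss} follows from $|a|\leq\eps+|a|^2/\eps$. Hence Theorem \ref{t:lw} applies to these schemes as long as their values stay in $P$.

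\section{Proof of the theorems}\label{s:proof}

Convex integration turns a subsolution into solutions wherever it lies in the interior of a suitable hull. A weak limit $Z$ of numerical solutions need not lie there, and mollifying it would change the initial values. Two ideas resolve this.

First, every point of $\K(P)$ is a mixture of states of \emph{equal pressure} from a larger compact set. Any two such states are joined by a contact discontinuity, so the whole convex hull is available for convex integration.

Second, near almost every point where $Z$ has a defect, some other bounded subsolution with the same datum lies in the interior. We find it by duality. The obstruction would be a test function, and we exclude this by reading the test function as a field of entropy variables.

\subsection{Convex hulls}
Fix $\bar p>0$. Every affine function on the hyperplane $\{p=\bar p\}$ is the restriction of a linear form $L$ on $\V$. For a state $w$ put $\tilde\theta=\theta(\bar p/p)^{1/c_p}$, so that $s=c_p\log\tilde\theta-\log\bar p$. Then
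\begin{equation}\label{Lam}
\frac{L(X(w))}\rho=\Lambda(u,\tilde\theta)+B(u)(\theta-\tilde\theta),\qquad \Lambda(u,\theta):=A(u)+B(u)\theta-a(u)\log\theta .
\end{equation}
Here $B$ and $a$ are affine, and their gradients are nonzero multiples of the coefficients of $Q$ and $J$ in $L$. The polynomial $A$ has degree $\leq3$ and cubic part $(\nabla_uB\cdot u)|u|^2/(2c_p)$.

Suppose that $\Lambda\geq0$ for all $u$ and all $\theta>0$. Letting $\theta\to\infty$ and $\theta\to0$ gives $B\geq0$ and $a\geq0$ everywhere. Therefore
\begin{equation}\label{rigid}
\begin{gathered}
a,B\text{ are nonnegative constants},\qquad B=0\ \Rightarrow\ a=0,\\
A\text{ is convex and of degree}\leq2 .
\end{gathered}
\end{equation}

Let $S(\rho,p)=\rho(c_v\log p-c_p\log\rho)$. This function is strictly concave.

\begin{lemma}\label{l:open}
Every compact subset of the open convex set
\[ \mathcal U=\{X:\ \rho>0,\ p>0,\ \Pi>m\otimes m/\rho,\ S<S(\rho,p)\} \]
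lies in $\interior\K(P_1)$ for some compact set $P_1$ of states.
\end{lemma}
\begin{proof}
Let $X\in\mathcal U$ have pressure $\bar p$, and let $L\geq0$ on all states of pressure $\bar p$. By \eqref{rigid},
\[ L(X)=\rho\Lambda\Big(\frac m\rho,\frac{\bar p}\rho\Big)+\frac12A'':\Big(\Pi-\frac{m\otimes m}\rho\Big)+\frac a{c_p}\big(S(\rho,\bar p)-S\big)\geq0 . \]
So $\mathcal U$ lies in the closed convex hull of all states, and hence in the interior of the convex hull. Each of its points is then interior to the hull of finitely many states.
\end{proof}

Let $K_p^M$ be the set of all $X(w)$ with pressure $p$, $|u|\leq M$ and $1/M\leq\theta\leq M$.

\begin{lemma}\label{l:iso}
For every compact set $P_1$ of states there is an $M$ such that
\[ \K(P_1)\cap\{p=\bar p\}\subset\conv K^M_{\bar p}\qquad\text{for all }\bar p>0. \]
\end{lemma}
\begin{proof}
Only $\bar p$ between the extreme pressures of $P_1$ matter. For these, the pairs $(u,\tilde\theta)$ with $w\in P_1$ lie in a compact set $\Theta$.

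\emph{Claim.} Given $\eps>0$, the following holds for all large $M$. Suppose that $\Lambda\geq0$ for $|u|\leq M$, $1/M\leq\theta\leq M$, and that $\Lambda\leq1$ at two points $(u_0,\theta_0),(u_1,\theta_1)\in\Theta$. Then
\begin{equation}\label{two}
|B(u_1)-B_0|\leq\eps\big(1+\sqrt{B_0}\big),\qquad B_0:=\max(B(u_0),0).
\end{equation}

\emph{Step 1: the claim implies the lemma.} Let $L\geq0$ on $K^M_{\bar p}$, and let $(u_0,\theta_0)$ minimize $\Lambda$ on $\Theta$. Applying \eqref{two} to multiples of $\Lambda$ gives $|B-B_0|\leq\eps(\Lambda+\sqrt{B_0\Lambda})$ on $\Theta$. For $w\in P_1$, with $k=1/c_p$ and $z=\bar p/p$,
\[ \theta-\tilde\theta-\frac{p-\bar p}{c_p\rho}=\theta(1-k+kz-z^k)\geq c(\theta-\tilde\theta)^2 . \]
Hence, by \eqref{Lam},
\[ \frac1\rho\Big(L(X(w))-B_0\frac{p-\bar p}{c_p}\Big)\geq\Lambda-\eps\big(\Lambda+\sqrt{B_0\Lambda}\big)|\theta-\tilde\theta|+cB_0(\theta-\tilde\theta)^2 . \]
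The right side is nonnegative if $\eps$ is small, depending only on $P_1$. Averaging shows that $L\geq0$ on $\K(P_1)\cap\{p=\bar p\}$. The lemma follows by separation.

\emph{Step 2: normalization.} Suppose that \eqref{two} fails along a sequence $M\to\infty$. We pass to subsequences freely. Put $\delta=|u_1-u_0|$ and restrict $\Lambda$ to the line $u=u_0+z(u_1-u_0)$, $z\in\R$. It is nonnegative for $|z|\leq M/(2\delta)$ and $1/M\leq\theta\leq M$, and $A'''=3B'\delta^2/c_p$.

If the coefficients of $A,B,a$ as polynomials in $z$ stay bounded, their limits satisfy \eqref{rigid}. Then $B(u_1)-B_0\to0$, a contradiction.

Otherwise divide by the largest modulus of a coefficient. The limit is nonzero, satisfies \eqref{rigid}, and vanishes at a point with $z=0$ and at a point with $z=1$. So the limiting $A$ is constant, the limiting $B$ is positive, and $a/B=\lim\theta_0$ in the limit. We may therefore divide by $B(u_0)=:1/\eta$ instead, and obtain
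\[ B=1+\beta z,\qquad a=a_0+\alpha z,\qquad \alpha,\beta\to0,\qquad \lim a_0\in(0,\infty). \]
Now $\Lambda\leq\eta$ at the two points, and the failure of \eqref{two} gives $\eta\lesssim\beta^2$.

\emph{Step 3: contradiction.} Put
\[ \mu=|\alpha|+|\beta|,\qquad \zeta=|\alpha-a_0\beta|\lesssim\mu,\qquad \ell=\min\big(M/(2\delta),\,c/\mu\big)\to\infty . \]
On $[-\ell,\ell]$ the functions $a$ and $B$ lie between fixed positive bounds. Hence
\[ G(z):=\min_\theta\Lambda=A+a-a\log(a/B) \]
is nonnegative there, and $G(0),G(1)\leq\eta$. One computes $G''=A''-\zeta^2/(aB^2)$. The logarithm of $1/(aB^2)$ has second derivative $\alpha^2/a^2+2\beta^2/B^2$. It follows that
\begin{equation}\label{der}
G'''=3\beta\delta^2/c_p+O(\zeta^2\mu),\qquad G''''\leq-c\,\zeta^2\mu^2 .
\end{equation}
The coefficients of a divided difference alternate in sign. Since $G\geq0$ and $G(0),G(1)\lesssim\beta^2$, this gives the one-sided bounds
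\begin{align*}
G[0,\tfrac12,1]&\lesssim\beta^2,& -G[-\ell,0,\tfrac12,1,\ell]&\lesssim\beta^2/\ell^2,\\
G[-\ell,0,\tfrac12,1]&\lesssim\beta^2/\ell,& -G[0,\tfrac12,1,\ell]&\lesssim\beta^2/\ell .
\end{align*}
A divided difference of order $j$ is a value of $G^{(j)}/j!$. So \eqref{der} yields first $\zeta\mu\lesssim|\beta|/\ell$, and then
\[ |\beta|\delta^2\lesssim\beta^2/\ell+\zeta^2\mu\lesssim|\beta|\mu/\ell\lesssim|\beta|/\ell^2 . \]
Thus $\ell\delta$ is bounded, which forces $\ell=c/\mu$. Consequently $\zeta\lesssim|\beta|$, so $\mu\lesssim|\beta|$, and $|G'''|\lesssim\ell^{-3}$.

The bound on $G[0,\frac12,1]$ now gives $G''\lesssim\ell^{-2}$ on all of $[-\ell,\ell]$. Since $|G'|\leq\eta$ somewhere in $[0,1]$, we get $0\leq G\lesssim1$ on $[-\ell,\ell]$. So the cubic $A$ is bounded on $[-\ell,\ell]$, and therefore also at $z=-2/\beta=O(\ell)$. At that point $B=-1$, while $a$ and $|z|\delta$ are bounded. Taking $\theta=M$ gives $\Lambda<0$, a contradiction.
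\end{proof}

\subsection{A potential with bounded gradient}
Every $\psi\in\R^{d+3}$ with $\psi_S>0>\psi_E$ can be written as $\psi_S\Xi(w_\psi)$ for a unique state $w_\psi$. Godunov's potential \cite{God} is
\[ H^*(\psi)=\psi^TF(w_\psi)=\psi_S\,\rho\,(1,u). \]
It satisfies
\begin{equation}\label{god}
\nabla_\psi H^*=F(w_\psi),\qquad H_0^*(\psi)-\psi\cdot F_0(X)=\psi_S\mathcal L_{w_\psi}(X).
\end{equation}
We need a substitute that is defined on the whole half-space $\mathbb H=\{\psi_S\geq0\}$ and has bounded gradient.

A \emph{potential} is a pair $(H,\bX)$, where $H:\mathbb H\to\R^{d+1}$ is Lipschitz and positively homogeneous of degree one, and $\bX:\mathbb H\to\V$ is bounded and Borel. We require that
\begin{equation}\label{chain}
\Div H(\psi)=\nabla\psi:F(\bX(\psi))\quad\text{a.e.}
\end{equation}
for every smooth $\mathbb H$-valued function $\psi(y)$. The value $\bX(0)$ does not affect \eqref{chain}.

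\begin{lemma}\label{l:pot}
There are a compact set $P_1\supset P$ of states, numbers $\delta,\lambda\in(0,1)$ and a potential with the following properties. Here $\K=\K(P_1)$, and $X\in\K(P)$, $X'\in\K$, $\psi\in\mathbb H$ are arbitrary.
\begin{itemize}
\item[(a)] $(1-\delta)X+\delta\bX(\psi)\in\K$.
\item[(b)] $H_0(\psi)-\psi\cdot F_0((1-\lambda)X+\lambda X')\geq c|\psi|D(X')$.
\item[(c)] There are $e\in\R^{d+3}$ and $Y_v\in\V$ $(v\in\R^d,\ |v|\leq1)$ with $F(Y_v)=e\otimes(1,v)$, such that all points $X+\delta Y_v$ lie in one compact subset of $\interior\K$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Step 1: tangent cones.} Linearize the last two inequalities defining $\mathcal U$ at $X(w)$. For $Y=(\rho',m',\Pi',p',Q',S',J')$ this gives
\[ R_w(Y)=\Pi'-m'\otimes u-u\otimes m'+\rho'u\otimes u,\qquad G_w(Y)=(s-c_p)\rho'+c_vp'/\theta-S' . \]
A direct calculation shows that
\begin{equation}\label{pair}
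-\Xi(w)\cdot F_0(Y)=G_w(Y)+\tr R_w(Y)/(2\theta).
\end{equation}
Let $\T_w=\{Y:R_w(Y)>0,\ G_w(Y)>0\}$, and put
\[ \T=\bigcap_{w\in P}\T_w,\qquad \W=\bigcap_{w\in P}\big(X(w)+\T_w\big). \]
Both sets are open and convex, and neither restricts the components $Q,J$. We have $\W+\overline\T\subset\W$. Adding a large multiple of an element of $\T$ moves any bounded set into a compact subset of $\W$. For any state $w'$, the vector $Y=X(w')-X(w)$ has $R_w(Y)\geq0$. By strict concavity it has $G_w(Y)>0$ unless $(\rho',p')=(\rho,p)$.

\emph{Step 2: beams.} Let $\kappa=c_v-d/2$. For $\mu,q,\tau\in\R$ and $v\in\R^d$, define the \emph{beam}
\[ Y(\mu,v,q,\tau)=(\mu,\ \mu v,\ \mu v\otimes v-qI,\ q,\ Ev,\ \tau,\ \tau v),\qquad E=\tfrac12\mu|v|^2+\kappa q . \]
Then $F(Y)=e\otimes(1,v)$, where $e=F_0(Y)=(\mu,\mu v,E,\tau)$. So each beam defines a potential
\begin{equation}\label{beam}
H=(\psi\cdot e)_+(1,v),\qquad \bX=1_{\{\psi\cdot e>0\}}Y .
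\end{equation}
We say that the beam is \emph{on} where $\psi\cdot e>0$. Since $R_w(Y)=\mu(v-u)\otimes(v-u)-qI$, a beam lies in $\T$ if first $-q$ and then $-\tau$ is taken large.

Fix such beams $Y^k\in\T$, one for each $\mu=\pm1$ and each $v$ that is zero or a coordinate unit vector. Let $\Sigma$ be the compact set of unit vectors in $\mathbb H$ at which no $Y^k$ is on. On $\Sigma$ we have $(\psi_E,\psi_S)\neq0$, so the inverse temperature $b=-\psi_E/\psi_S\in[-\infty,\infty]$ is defined.

Next, let $Y^\pm_\tau\in\V$ have $\Pi=I/d$, $S=\tau$, $\rho=0$, $m=Q=J=0$, and the pressure $q^\pm$ for which $E=\pm1$. Put $I^+=[1/N,2/N]$ and $I^-=[-2N,-N]$. Fix $N$ so large that $Y^\pm_\tau\in\T$ for $\tau\in I^\pm$, and that $3/N<1/\theta<N/2$ on $P$. Let $P_0$ be the compact set of states $w_\psi$ with $\psi\in\Sigma$ and $1/N\leq b\leq2N$.

\emph{Step 3: extending $H^*$.} We claim that some potential equals $(H^*,X(w_\psi))$ whenever $w_\psi\in P_0$.

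If $\kappa\neq0$, note that $H^*$ is the gradient of $\psi_S^2\rho(w_\psi)$ with respect to $(\psi_\rho,\psi_m)$. Multiply this function by a cutoff that is smooth on the unit sphere and homogeneous of degree zero, and let $H$ be the same gradient of the product. The upper square block of $\nabla_\psi H$ is symmetric. Since $\kappa\neq0$, the map $F$ is a bijection onto such matrices, and this defines $\bX$.

If $\kappa=0$, we use a Maxwellian. From $\int(z-\tau)_+\exp(\tau)\,d\tau=\exp z$ we get
\[ H^*(\psi)=\frac{\exp(-c_p)}{(2\pi)^{d/2}}\iint\big(\psi\cdot F_0(Y(1,v,0,-\tau))\big)_+(1,v)\exp(\tau)\,d\tau\,dv . \]
Restrict the integral to $\tau\leq N'-|v|^2/N'$. For large $N'$ this changes nothing for $w_\psi$ near $P_0$. The result is an absolutely convergent superposition of potentials \eqref{beam}. Where $w_\psi\in P_0$, replace its $\bX$ by $X(w_\psi)$, which has the same image under $F$.

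\emph{Step 4: three corrections.} We add three potentials so that, for every $\psi\neq0$,
\begin{equation}\label{alt}
\bX(\psi)\text{ lies in }X(P_0)\text{ or in a fixed compact subset of }\W .
\end{equation}
All three vanish on $\Sigma_0=\Sigma\cap\{3/N\leq b\leq N/2\}$, where the first alternative holds.

(i) For $b_0=3/N$ and for $b_0=N/2$, take the open half-space bounded by $\psi_E+b_0\psi_S=0$ that misses $\Sigma_0$. On it, add $\eps Y(0,0,-1,-\kappa b_0)$ to $\bX$ and $-\eps\kappa(\psi_E+b_0\psi_S)$ to $H_0$. This preserves \eqref{chain}. It raises $R_w$ by $\eps I$ and changes $G_w$ by $O(\eps)$.

On $(\Sigma\setminus\Sigma_0)\cap\{1/N\leq b\leq2N\}$, the temperature of $w_\psi$ stays away from those of $P$. Hence $G_w(X(w_\psi)-X(w))\geq c$ there for all $w\in P$. For small $\eps$, the values of $\bX$ on this set therefore lie in a compact subset of $\W$.

(ii) For the rest of $\Sigma$ we would like to add to $\bX$ the term
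\begin{equation}\label{ideal}
N_1\sum_\pm\int_{I^\pm}1_{\{\pm\psi_E+\tau\psi_S>0\}}\,Y^\pm_\tau\,d\tau .
\end{equation}
It lies in $\overline\T$. On each of the sets $b\leq1/N$ and $b\geq2N$ it is $N_1$ times a fixed element of $\T$. For large $N_1$ it would thus give \eqref{alt} on all of $\Sigma$.

To obtain a potential, replace $Y^\pm_\tau$ by the $2d$ beams
\[ Y\Big(\frac{1/d+q^\pm}{2V^2},\ v,\ \frac{q^\pm}{2d},\ \frac\tau{2d}\Big),\qquad v\text{ on a coordinate axis},\ |v|=V, \]
each switched as in \eqref{beam}. Let $V\to\infty$. Apart from the components $Q,J$, these beams stay bounded and their sum tends to $Y^\pm_\tau$. Each has $F_0=F_0(Y^\pm_\tau)/(2d)+O(1/V)$. So on $\Sigma$ its switch differs from the one in \eqref{ideal} only if $\pm\psi_E+\tau\psi_S=O(1/V)$.

As $(\psi_E,\psi_S)$ is bounded away from zero on $\Sigma$, this happens for a set of $\tau$ of measure $O(1/V)$. On $\Sigma_0$ it does not happen at all for large $V$. We can therefore fix $V$ so that \eqref{alt} holds on $\Sigma$.

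(iii) The sum built so far has bounded $\bX$. Outside $\Sigma$, some $Y^k$ is on. Adding a large multiple of the potentials of the $Y^k$ gives \eqref{alt} everywhere. Finally choose $\bX(0)\in X(P)$.

By \eqref{pair}, $\Xi(w)\cdot F_0(Y^k)<0$ for $w\in P$. So the cone over $\Sigma_0$ is a neighbourhood of $\Xi(P)$, and $H=H^*$ on it.

\emph{Step 5: verification.} Take $Y_v=Y(0,v,-1,\tau)\in\T$ with a fixed $\tau\ll0$. Then the points $X(w)+Y_v$ with $w\in P$, $|v|\leq1$ also form a compact subset of $\W$.

For $w\in P$ and $X''\in\W$, the point $(1-\delta)X(w)+\delta X''$ lies in $\mathcal U$ for all small $\delta>0$. Since $\mathcal U$ is open and convex, one $\delta$ serves all $w\in P$ and all $X''$ in a compact subset of $\W$. Lemma \ref{l:open} now provides $P_1\supset P\cup P_0$ such that (a) and (c) hold for $X\in X(P)$. They extend to $\K(P)$ by convexity.

For (b), fix $w\in P$ and let $g(\psi)=H_0(\psi)-\psi\cdot F_0(w)$. By \eqref{chain},
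\[ \frac d{d\tau}\,g(\psi+\tau\Xi(w))=-\mathcal L_w\big(\bX(\psi+\tau\Xi(w))\big)\quad\text{for a.e. }\tau>0, \]
and this is $\leq0$ by \eqref{alt} and \eqref{pair}. Let $\psi$ be a unit vector that is not a multiple of $\Xi(w)$. For large $\tau$, \eqref{god} applies at $\psi+\tau\Xi(w)$, so $g(\psi)\geq g(\psi+\tau\Xi(w))>0$.

By compactness and convexity, $H_0(\psi)-\psi\cdot F_0(X)\geq c|\psi|$ for $X\in\K(P)$ and $\psi$ outside the cone over $\Sigma_0$. For such $\psi$, (b) holds with small $\lambda$. Inside the cone it follows from \eqref{god}, $0\leq D\leq\mathcal L_{w_\psi}$ and $\psi_S\geq c|\psi|$.
\end{proof}

From now on $P_1$ and $\K$ are those of Lemma \ref{l:pot}. Let $K_p=K_p^M$, with $M$ from Lemma \ref{l:iso}. Let $P'$ consist of the states with $|u|\leq M$, $1/M\leq\theta\leq M$ and pressure between the extreme pressures of $P_1$. We enlarge $M$ so that $P_1\subset P'$.

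\subsection{Interior subsolutions}
Duality between relaxed solutions and test functions was used for conservation laws with a convex entropy by Brenier \cite{Bre}. Lemma \ref{l:pot} lets us use it under an $L^\infty$ constraint.

\begin{lemma}\label{l:dual}
Let $Z$ be a subsolution with values in $\K(P)$. There are a continuous function $\omega\geq0$ on $[0,T]\times\R^d$ and a subsolution $Z_*$ with values in $\K$ such that
\begin{itemize}
\item[(a)] if $\omega(t,x)>0$, then $\omega(t',x)>0$ for $t\leq t'\leq T$;
\item[(b)] $\dist(Z_*,\partial\K)\geq c\,\omega$ almost everywhere;
\item[(c)] $Z_*=Z\in X(P)$ almost everywhere on $\{\omega=0\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the set of all subsolutions with values in $\K$. It is closed under countable convex combinations, and $D$ is concave and nonnegative. So there is $Z'\in\mathcal Z$ such that $\{D(Z')>0\}$ contains $\{D(Z'')>0\}$, up to a null set, for every $Z''\in\mathcal Z$. Put
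\[ \omega_v(t,x)=\int_0^tD(Z')(t-\tau,x-\tau v)\,d\tau,\qquad \omega=\int_{|v|<1}\omega_v\,dv . \]
The function $\omega$ is the convolution of a bounded function with an integrable kernel, so it is bounded and continuous. It is positive at $y$ exactly when the backward cone of $y$ meets $\{D(Z')>0\}$ in positive measure. This gives (a).

It also shows that $\omega>0$ at all density points of $\{D(Z')>0\}$. So for any $Z_*\in\mathcal Z$ we have $D((Z+Z_*)/2)=0$ a.e.\ on $\{\omega=0\}$, which gives (c).

For (b), fix $X_c\in\interior\K$ and a small $\eps>0$. The fields with values in $(1-\eps\omega)\K+\eps\omega X_c$ form a weakly compact convex set. Suppose that it contains no subsolution. By the minimax principle, there is a test function $\psi$ with $I_\psi>0$ on the whole set. Define
\[ L(X)=\nabla\psi(y):F(X),\qquad \mu(y)=\min_\K L,\qquad A=\int\omega\,(L(X_c)-\mu)\,dy . \]
Minimizing $I_\psi$ pointwise gives
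\[ \int\mu\,dy+\eps A+\int\psi(0,x)\cdot F_0(w_0)\,dx>0 . \]
Hence
\begin{equation}\label{gap}
\int(L(Z'')-\mu)\,dy+\big(-I_\psi(Z'')\big)<\eps A\qquad(Z''\in\mathcal Z).
\end{equation}
Both terms on the left are nonnegative, so $A>0$.

Since $(T-t)\psi$ is a test function, $I_{t\psi}(Z'')\geq TI_\psi(Z'')$. With \eqref{gap} this gives
\begin{equation}\label{lower}
\int\psi\cdot F_0(Z'')\,dy=I_{t\psi}(Z'')-\int tL(Z'')\,dy\geq-\int t\mu\,dy-T\eps A .
\end{equation}
By Lemma \ref{l:pot}(a), $L(\bX(\psi))\geq\mu-(L(Z)-\mu)/\delta$. So \eqref{chain} and \eqref{gap} give
\begin{equation}\label{upper}
\int H_0(\psi)\,dy=-\int tL(\bX(\psi))\,dy\leq-\int t\mu\,dy+T\eps A/\delta .
\end{equation}
Subtract \eqref{lower}, with $Z''=(1-\lambda)Z+\lambda Z'$, from \eqref{upper}. By Lemma \ref{l:pot}(b),
\begin{equation}\label{small}
\int|\psi|\,D(Z')\,dy\lesssim\eps A .
\end{equation}

By Lemma \ref{l:pot}(c), there is $\delta'>0$ with $Z+\delta Y_v\in(1-\delta')\K+\delta'X_c$ for $|v|\leq1$. Applying $L$ gives
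\[ \delta'(L(X_c)-\mu)\leq L(Z)-\mu+\delta\,(1,v)\cdot\nabla(\psi\cdot e). \]
Multiply by $\omega_v$ and integrate over $y$ and $v$. The function $\omega_v$ is bounded, vanishes at $t=0$ and satisfies $(1,v)\cdot\nabla\omega_v=D(Z')$. After an integration by parts, \eqref{gap} and \eqref{small} therefore give $A\lesssim\eps A$. The constant is independent of $\eps$ and $\psi$, so this is impossible for small $\eps$. Thus the set contains a subsolution $Z_*$, and (b) follows.
\end{proof}

\subsection{Localization}
Let $\V_0=\{X\in\V:p=0\}$. For $0\neq k\in\R^{d+1}$, the map $\A(k):\V_0\to\R^{d+3}$, $X\mapsto F(X)k$, is onto. To see this, solve successively for $m,\Pi,Q,J$ if $k$ has a nonzero spatial part, and for $\rho,m,\tr\Pi,S$ otherwise. So $\det(\A\A^T)(k)$ is a homogeneous elliptic polynomial.

Let $\Phi$ be its standard fundamental solution \cite[Theorem 7.1.20]{Hor}, and put
\[ \Gamma=\big(\A^T\operatorname{adj}(\A\A^T)\big)(\nabla)\Phi . \]
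This kernel is smooth away from $0$ and homogeneous of degree $-d$, and $\A\Gamma=\delta_0I$. If we first cut off $\Phi$ smoothly to the unit ball, we get a kernel $\Gamma_1$ with $\A\Gamma_1=(\delta_0-\phi_1)I$, where $\phi_1$ is a smooth scalar function. Rescaling gives $\Gamma_r$ and $\phi_r$ with the same relation, supported in the ball of radius $r$.

For $\chi\in C_c^\infty$ and a field $W$, define
\[ \mathcal CW=\chi W-\Gamma_r*(F(W)\nabla\chi)-\phi_r*(\chi W). \]
This field is supported within distance $r$ of $\supp\chi$. It is $\V_0$-valued if $W$ is, and
\begin{equation}\label{cut}
\A\,\mathcal CW=\chi\A W-\phi_r*(\chi\A W).
\end{equation}
Since the kernels are integrable,
\begin{equation}\label{unif}
W^k\to0\text{ weakly}\quad\Longrightarrow\quad \mathcal CW^k-\chi W^k\to0\text{ uniformly}.
\end{equation}

For a ball $B$ of radius $r$, let $\chi_B$ be a fixed cutoff, rescaled, with $1_B\leq\chi_B\leq1_{2B}$. For $0<\ell<\frac12$, let $\eta$ be a standard mollifier of radius $\ell r$.

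\begin{lemma}\label{l:moll}
There is a linear operator
\[ \mathcal S_{B,\ell}W=(1-\chi_B)W+\chi_B\,\eta*W+\mathcal EW \]
that preserves \eqref{lin} in every open set containing $\overline{4B}$. The field $\mathcal EW$ is supported in $4B$, is continuous if $W$ is bounded, and satisfies
\[ \|\mathcal EW\|_{L^q}\lesssim\ell^{1/2}\|W\|_{L^q(4B)}\qquad(q=1,\infty). \]
\end{lemma}
\begin{proof}
By scaling let $r=1$, and take $\chi=\chi_B$. Write $\eta-\delta_0=\Div\zeta$, where $\zeta$ is a radial vector field supported in the ball of radius $\ell$, with $\|\zeta\|_{L^1}\leq\ell$. Let $\sigma=\Div(S,J)$ be the last component of $\A W$.

To define $\mathcal S_{B,\ell}W$, take $W+(\eta-\delta_0)*\mathcal CW$ and add $\zeta*\phi_1*(\chi\sigma)$ to its components $(S,J)$. If \eqref{lin} holds, then by \eqref{cut}
\[ \A\,\mathcal S_{B,\ell}W=\big((1-\chi)\sigma+\eta*(\chi\sigma)\big)e_S . \]

The error $\mathcal EW$ consists of the commutator $\eta*(\chi W)-\chi\,\eta*W$, which has operator norm $O(\ell)$, and of convolutions applied to $\chi W$ and $F(W)\nabla\chi$. For the latter, note that $\chi\sigma=\Div(\chi(S,J))-(S,J)\cdot\nabla\chi$. The kernels are $(\eta-\delta_0)*\Gamma_1$, $(\eta-\delta_0)*\phi_1$, $\zeta*\phi_1$ and $\zeta*\nabla\phi_1$. Their $L^1$ norms are $O(\ell\log(1/\ell))$.
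\end{proof}

The next lemma converts a residual that is small on average into a uniformly small violation of the pointwise constraint. Its iteration is that of M\"uller's truncation theorem for gradients \cite{Mul}.

\begin{lemma}\label{l:trunc}
Let $(w^h)$ have values in $P$ and vanishing residual, and let $O\Subset(0,T)\times\R^d$ be open. Then there are fields $X^h$ satisfying \eqref{lin} in $O$ such that
\[ \|X^h-X(w^h)\|_{L^1(O)}\to0,\qquad \|\dist(X^h,\K(P))\|_{L^\infty(O)}\to0 . \]
\end{lemma}
\begin{proof}
\emph{Step 1: removing the residual.} Choose open sets $O\Subset O_1\Subset O_2\Subset O_3\Subset(0,T)\times\R^d$. By \eqref{res} and the minimax principle, there are matrix-valued measures $R^h$ on $\overline{O_3}$, with total variation tending to zero, such that
\[ \Div(F(w^h)+R^h)=\sigma^he_S\ \text{ in }O_3,\qquad\sigma^h\geq0 . \]
Mollify on a scale so small that $X(w^h)$ changes by $o(1)$ in $L^1(O_2)$. We obtain smooth $\K(P)$-valued fields $W^h$, and smooth $R^h\to0$ in $L^1(O_2)$, with the same relation in $O_2$.

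Let $g$ be $\A W^h$ with its last component replaced by zero. Take $\chi\in C_c^\infty(O_2)$ with $\chi=1$ on $O_1$. The function $g$ is the divergence of a bounded field, and also of a field that tends to zero in $L^1$. By the $L^2$ and weak $L^1$ Calder\'on-Zygmund estimates, $\Gamma*(\chi g)$ is bounded in $L^2(O_2)$ and tends to zero in measure. Hence it tends to zero in $L^1(O_2)$.

Subtract $\Gamma*(\chi g)$ from $W^h$, and add the last row of $R^h$ to $(S,J)$. The new field $W$ satisfies \eqref{lin} in $O_1$ and is within $o(1)$ of $X(w^h)$ in $L^1(O_1)$. Redefine it outside $O_1$ as a constant from $\K(P)$.

\emph{Step 2: one truncation.} Let $\K'$ be a compact convex set within distance one of $\K(P)$. Write $W=W_0+W_1$, with $W_0\in\K'$ and $|W_1|=\dist(W,\K')$. Put $\lambda=\int|W_1|$, and $a=\ell^{d+2}$ for a small $\ell$.

Around almost every point of $\{|W_1|>a\}$ there is a largest ball on which $|W_1|$ has mean $a$. On larger concentric balls the mean is smaller. The radii are $\lesssim(\lambda/a)^{1/(d+1)}$. By Vitali's lemma we can select such balls $B_i$ so that the $4B_i$ are disjoint and the $20B_i$ cover almost all of $\{|W_1|>a\}$.

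Put $\lambda'=\sum_i\int_{B_i}|W_1|$. The integral of $|W_1|$ over $\{|W_1|>a\}\setminus\bigcup B_i$ is at most
\[ \min(\lambda-\lambda',\ 20^{d+1}\lambda')\leq(1-2c_0)\lambda,\qquad c_0=c_0(d)>0 . \]
Apply all the $\mathcal S_{B_i,\ell}$ to $W$, and call the result $W'$. In each ball,
\[ |\chi_{B_i}\eta*W_1|\lesssim a\ell^{-d-1}=\ell,\qquad |\mathcal EW_0|\lesssim\ell^{1/2} . \]
The terms $\mathcal EW_1$ have total $L^1$ norm $\lesssim\ell^{1/2}\lambda$. So there is a convex $O(\ell^{1/2})$-neighbourhood $\K''$ of $\K'$ such that, for small $\ell$,
\[ \int\dist(W',\K'')\leq(1-c_0)\lambda,\qquad \|W'-W\|_{L^1}\lesssim\lambda+\sum_i|B_i|\lesssim\lambda/a . \]
The region where \eqref{lin} holds shrinks by a distance $O((\lambda/a)^{1/(d+1)})$.

\emph{Step 3: iteration.} Start with $\K'=\K(P)$, and choose $\lambda_0=o(1)$ larger than the initial $\lambda$. In step $j$, use $\ell_j=((1-c_0)^j\lambda_0)^{1/(2d+4)}$, so that $\lambda/a\leq((1-c_0)^j\lambda_0)^{1/2}$. The changes in $L^1$, the enlargements of the convex set and the losses of the region are then bounded by geometric series whose sums tend to zero with $\lambda_0$. The $L^1$ limit is the required $X^h$.
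\end{proof}

\subsection{Convex integration}
We follow the Baire category argument of \cite{DS1,DS2}. The energy flux is treated as an unknown, as in \cite{Mar}, and the density oscillates at a prescribed pressure, as in inhomogeneous incompressible flow \cite{GKS}.

\begin{lemma}\label{l:ci}
Let $Y$ be a subsolution with values in $\K$, and let $\Omega\subset(0,T)\times\R^d$ be open. Suppose that $Y\in X(P)$ a.e.\ outside $\Omega$, and that $\dist(Y,\partial\K)$ is locally bounded away from zero in $\Omega$. Then $Y$ is a weak limit of fields $X(\tilde w)$, where the $\tilde w$ are entropy solutions with values in $P'$ and initial values $w_0$.
\end{lemma}
\begin{proof}
\emph{Step 1: continuity.} Cover $\Omega$ by balls $B_i$ such that the $4B_i\Subset\Omega$ form a locally finite family in $\Omega$. Apply $\mathcal S_{B_i,\ell_i}$ for $i=1,2,\dots$ in turn. Choose $\ell_i$ so small that the values on $4B_i$ remain in a compact subset of $\interior\K$, and that the field changes by at most $2^{-i}\eps$ in $L^1$.

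Step $i$ makes the field continuous on $B_i$ and preserves continuity elsewhere. The limit is a subsolution, and $\eps$ is arbitrary. So we may assume that $Y$ is continuous on $\Omega$ with values in $\interior\K$.

\emph{Step 2: waves.} Let $\mathcal O$ be the set of $X\in\V$ that are interior to $\conv K_p$ within the hyperplane of pressure $p=p(X)>0$. It is open, because the points of $K_p$ depend continuously on $p$. By Lemma \ref{l:iso} it contains $\interior\K$.

Let $X\in\mathcal O$. Write $X=\sum\lambda_iX_i$ as a convex combination of at most $\dim\V$ points of $K_p$. Number them so that $\lambda_1$ is the largest weight and $\lambda_i|X_i-X_1|$ is largest for $i=2$. Then $W=\frac12\lambda_2(X_2-X_1)\in\V_0$ satisfies
\[ |W|\geq c\dist(X,K_p),\qquad X+[-1,1]W\subset\mathcal O, \]
the latter because $X\pm2W\in\conv K_p$.

Since $d\geq2$, there is a unit vector $\nu$ with $u_1\cdot\nu=u_2\cdot\nu$. For $k=(-u_1\cdot\nu,\nu)$ and $i=1,2$, we have $F(X_i)k=(0,p\nu,p\,u_1\cdot\nu,0)$. Hence $F(W)k=0$.

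Take $\mathcal C$ with $\chi=\chi_B$ and $r$ the radius of a ball $B$. By \eqref{cut}, the continuous $\V_0$-valued fields $\mathcal C(W\cos(jk\cdot y))$ are annihilated by $\A$. They are supported in $4B$. By \eqref{unif}, they differ from $\chi_BW\cos(jk\cdot y)$ by $o(1)$ uniformly as $j\to\infty$.

\emph{Step 3: Baire's theorem.} Let $O\subset\Omega$ be bounded and open. Let $\mathcal X_0$ be the set of $\mathcal O$-valued fields $Y+W$ on $O$ with $W\in C_c(O;\V_0)$ and $\A W=0$. All of them have the same pressure $p(y)$, and they are uniformly bounded. Their weak closure $\mathcal X$ is a compact metric space.

Let $X\in\mathcal X_0$. By continuity, a direction $W$ chosen at one point also serves on a small ball around it. Place the waves of Step 2 in finitely many such disjoint balls $4B$ that carry half of $\int_O\dist(X,K_p)^2$. This gives $X^j\in\mathcal X_0$ with
\begin{equation}\label{pert}
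X^j\to X\text{ weakly},\qquad \liminf_j\|X^j-X\|_{L^2(O)}^2\geq c\int_O\dist(X,K_p)^2 .
\end{equation}

The inclusion $\mathcal X\to L^2(O)$ is a pointwise limit of continuous maps, namely mollifications. So its points of continuity are dense. Approximate such a point $X$ weakly, and hence strongly, by elements of $\mathcal X_0$. Applying \eqref{pert} to these and passing to a diagonal sequence shows that $X\in K_p$ a.e.

The field $X-Y$, extended by zero, is annihilated by $\A$ in all of $\R^{d+1}$. Therefore it does not change any $I_\psi$. We obtain the lemma by doing this in the intersection of $\Omega$ with each open unit lattice cube.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t:weak}]
Given the subsolution $Z$, take $Z_*$ and $\omega$ from Lemma \ref{l:dual}, and let $\Omega=\{\omega>0\}\cap\{0<t<T\}$. Lemma \ref{l:ci} applies to $(1-\eps)Z+\eps Z_*$ for every $\eps\in(0,1)$. Let $\eps\to0$, and recall that the weak topology is metrizable on bounded sets.
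\end{proof}

\begin{proof}[Proof of Theorem \ref{t:res}]
If $\tilde w^h$ is an entropy solution with values in $P'$, the supremum in \eqref{res} is $\lesssim\|w^h-\tilde w^h\|_{L^1(\Theta)}$. So the condition is necessary.

For sufficiency, put $\langle g\rangle=\int g\exp(-|x|)\,dy$. We must show that $\inf\langle|w^h-\tilde w|^2\rangle\to0$, where the infimum runs over all entropy solutions $\tilde w$ with values in $P'$ and initial values $w_0$. It suffices to do this along subsequences for which $X(w^h)$ has a weak limit $Z$.

By \eqref{res}, $Z$ is a subsolution with values in $\K(P)$. Take $Z_*$, $\omega$ and $\Omega$ as above. Outside $\Omega$ we have $Z=X(w)$ for some $P$-valued $w$, and $\mathcal L_w(X(w^h))\to0$ weakly. By \eqref{rel},
\begin{equation}\label{outside}
X(w^h)\to Z\quad\text{in }L^1_{\rm loc}\text{ outside }\Omega .
\end{equation}

Fix $\eps\in(0,1)$. Choose $\chi\in C_c^\infty(\Omega;[0,1])$ with $\langle1_\Omega(1-\chi)\rangle\leq\eps$, and $r>0$ such that the closed $r$-neighbourhood of $\supp\chi$ lies in $\Omega$. Lemma \ref{l:trunc} provides fields $X^h$ on a neighbourhood of $\supp\chi$. There $X^h\to Z$ weakly, $\A X^h=\sigma^he_S$ and $\A Z=\sigma e_S$.

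Let $Z^h$ be the field $Z+\mathcal C(X^h-Z)$, with
\begin{equation}\label{fix}
\int_0^t\big(\phi_r*(\chi(\sigma^h-\sigma))\big)(t',x)\,dt'
\end{equation}
added to its component $S$. By \eqref{cut}, $\A Z^h=((1-\chi)\sigma+\chi\sigma^h)e_S$. Also $Z^h=Z$ for small $t$, so $Z^h$ is a subsolution.

Since $\sigma^h\to\sigma$ in distributions, \eqref{fix} tends to zero uniformly. Together with \eqref{unif}, this gives
\[ Z^h=(1-\chi)Z+\chi X^h+o(1)\quad\text{uniformly}, \]
so $\dist(Z^h,\K)\to0$ uniformly. By Lemma \ref{l:dual}(a), $Z^h=Z$ outside a fixed compact subset of $\{\omega>0\}$. On that subset, $Z_*$ has a fixed positive distance from $\partial\K$. Hence
\[ Y^h=(1-\eps)Z^h+\eps Z_* \]
satisfies the hypotheses of Lemma \ref{l:ci} for small $h$. By \eqref{outside}, Lemma \ref{l:trunc} and the choice of $\chi$,
\[ \langle|Y^h-X(w^h)|\rangle\lesssim\eps+o(1). \]

For fixed $h$, the functional $X\mapsto\langle\mathcal L_{w^h}(X)\rangle$ is weakly continuous and vanishes at $X(w^h)$. So Lemma \ref{l:ci} and \eqref{rel} give an entropy solution $\tilde w^h$ with
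\[ c\,\langle|\tilde w^h-w^h|^2\rangle\leq\langle\mathcal L_{w^h}(X(\tilde w^h))\rangle\leq\langle\mathcal L_{w^h}(Y^h)\rangle+\eps\lesssim\eps+o(1). \]
The constants do not depend on $\eps$, which was arbitrary.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:lw}]
By Theorem \ref{t:res}, it remains to check \eqref{res}. Pick a point $y_C$ in each cell. Gauss' theorem and conditions (2)--(4) of Section \ref{s:grids} give, for small $h$,
\begin{equation}\label{gauss}
I_\psi(X(w^h))=\sum_C\int_{\partial C}(\psi-\psi(y_C))\cdot(F(w_C)n-f_C)-\sum_C\psi_S(y_C)\sigma_C .
\end{equation}
By quasiuniformity, $O(h^{-d-1})$ cells meet a given compact set. So for fixed $\psi$ the first sum is $O(1)$, as is the left side. Choosing $\psi=\varphi e_S$, with $\varphi\geq0$ and $\varphi=1$ near $\Theta$, shows that $\sum\sigma_C=O(1)$ over the cells near $\Theta$.

Now let $\supp\psi\subset\Theta$ and $|\nabla\psi|\leq1$. The last sum in \eqref{gauss} is nonnegative, and the initial faces contribute $O(h)$ to the first. Apply \eqref{diss} to the other faces. Each $\sigma_N$ occurs $O(1)$ times, so
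\[ I_\psi(X(w^h))\lesssim h+\eps+M_\eps h . \]
Let $h\downarrow0$ and then $\eps\downarrow0$.
\end{proof}

\section{A counterexample for nondissipative schemes}\label{s:counter}

When convergence is assumed, consistency and a discrete entropy inequality are enough \cite{E1}. They cannot replace \eqref{diss} in Theorem \ref{t:lw}.

\begin{exa}
Take space-time cubes of side $h$, the central flux $f_C=F((w_C+w_N)/2)\,n$ on interior faces, and constant initial values $w_0$. This flux is smooth, consistent and conservative, and its stencil has two cells. Let
\[ w^h=w_0+(-1)^j(\rho_0/2,0,0)\qquad\text{for }jh<t<(j+1)h . \]
The lateral fluxes of each cell cancel, and every flux in the time direction equals $F_0(w_0)$. So conditions (1)--(4) of Section \ref{s:grids} hold with $\sigma_C=0$.

Let $z$ be the periodic sawtooth with slope $(-1)^j$ on $(j,j+1)$, and let $\varphi\in C_c^\infty((0,T)\times\R^d)$ have positive integral. Take $\psi_\rho=h\varphi(y)z(t/h)$, with all other components zero. These functions are uniformly Lipschitz and may be smoothed, and
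\[ I_\psi(X(w^h))\to\frac{\rho_0}2\int\varphi\,dy>0 . \]
The residual does not vanish, so the conclusion of Theorem \ref{t:lw} fails.
\end{exa}

\section{Applications}\label{s:appl}

\subsection{Existence from a bound alone}
By Theorem \ref{t:weak}, an entropy solution with values in a compact set of states exists on $[0,T)$ if and only if there is an entropy measure-valued solution supported in such a set. In particular, suppose that Godunov's scheme, under the CFL condition of Section \ref{s:example}, stays bounded with density and pressure bounded away from zero on one sequence of quasiuniform grids. Then the Cauchy problem has a bounded entropy solution. No compactness estimate is needed.

\subsection{Uniqueness implies convergence}
Suppose that there is at most one entropy solution with values in $P'$ and initial values $w_0$. Then every $P$-valued sequence with vanishing residual converges to it in $L^1_{\rm loc}$, by Theorem \ref{t:res}. The usual form of this argument requires either strong compactness or uniqueness among measure-valued solutions. Conversely, if a bounded dissipative scheme fails to converge, then the exact problem has more than one bounded entropy solution for that same datum.

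\subsection{Vanishing viscosity}
Add $h\Delta_xU$ to the right side of \eqref{euler}, and suppose that the solutions $w^h$ with initial values $w_0$ stay in $P$. The entropy balance gives $h\int_\Theta|\nabla_xU^h|^2=O(1)$, so the supremum in \eqref{res} is $O(h^{1/2})$. By Theorem \ref{t:res}, these viscous solutions also approach the set of exact entropy solutions with initial values $w_0$ in $L^1_{\rm loc}$.

\begin{thebibliography}{FKKM20}

\bibitem[BM26]{BM} D.~W. Boutros and S.~Markfelder, \emph{Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data}, arXiv:2606.14308.

\bibitem[Bou04]{Bou} F.~Bouchut, \emph{Nonlinear stability of finite volume methods for hyperbolic conservation laws and well-balanced schemes for sources}, Birkh\"auser, 2004.

\bibitem[Bre18]{Bre} Y.~Brenier, \emph{The initial value problem for the Euler equations of incompressible fluids viewed as a concave maximization problem}, Comm. Math. Phys. \textbf{364} (2018).

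\bibitem[CF23]{CF} E.~Chiodaroli and E.~Feireisl, \emph{Glimm's method and density of wild data for the Euler system of gas dynamics}, arXiv:2304.14716.

\bibitem[CMS16]{CMS} C.~Canc\`es, H.~Mathis and N.~Seguin, \emph{Error estimate for time-explicit finite volume approximation of strong solutions to systems of conservation laws}, arXiv:1602.02128.

\bibitem[CVY21]{CVY} R.~M. Chen, A.~F. Vasseur and C.~Yu, \emph{Global ill-posedness for a dense set of initial data to the isentropic system of gas dynamics}, arXiv:2103.04905.

\bibitem[DiP85]{DP} R.~J. DiPerna, \emph{Measure-valued solutions to conservation laws}, Arch. Rational Mech. Anal. \textbf{88} (1985).

\bibitem[DS09]{DS1} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009).

\bibitem[DS10]{DS2} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{195} (2010).

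\bibitem[Ell06]{E2} V.~Elling, \emph{A possible counterexample to well posedness of entropy solutions and to Godunov scheme convergence}, Math. Comp. \textbf{75} (2006).

\bibitem[Ell07]{E1} V.~Elling, \emph{A Lax-Wendroff type theorem for unstructured quasiuniform grids}, Math. Comp. \textbf{76} (2007); arXiv:math/0509331.

\bibitem[FKKM17]{FKKM} E.~Feireisl, C.~Klingenberg, O.~Kreml and S.~Markfelder, \emph{On oscillatory solutions to the complete Euler system}, arXiv:1710.10918.

\bibitem[FKMT17]{FKMT} U.~S. Fjordholm, R.~K\"appeli, S.~Mishra and E.~Tadmor, \emph{Construction of approximate entropy measure-valued solutions for hyperbolic systems of conservation laws}, Found. Comput. Math. \textbf{17} (2017).

\bibitem[FLM18]{FLM} E.~Feireisl, M.~Luk\'a\v{c}ov\'a-Medvid'ov\'a and H.~Mizerov\'a, \emph{Convergence of finite volume schemes for the Euler equations via dissipative measure-valued solutions}, arXiv:1803.08401.

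\bibitem[FLSW19]{FLSW} E.~Feireisl, M.~Luk\'a\v{c}ov\'a-Medvid'ov\'a, B.~She and Y.~Wang, \emph{Computing oscillatory solutions of the Euler system via $\mathcal K$-convergence}, arXiv:1910.03161.

\bibitem[GHL19]{GHL} T.~Gallou\"et, R.~Herbin and J.-C. Latch\'e, \emph{On the weak consistency of finite volumes schemes for conservation laws on general meshes}, arXiv:1906.02973.

\bibitem[GKS21]{GKS} B.~Gebhard, J.~J. Kolumb\'an and L.~Sz\'ekelyhidi, Jr., \emph{A new approach to the Rayleigh-Taylor instability}, Arch. Ration. Mech. Anal. \textbf{241} (2021).

\bibitem[Glo26]{Inc} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}, preprint, arXiv:2612.15427.

\bibitem[God61]{God} S.~K. Godunov, \emph{An interesting class of quasilinear systems}, Dokl. Akad. Nauk SSSR \textbf{139} (1961).

\bibitem[HLL83]{HLL} A.~Harten, P.~D. Lax and B.~van Leer, \emph{On upstream differencing and Godunov-type schemes for hyperbolic conservation laws}, SIAM Rev. \textbf{25} (1983).

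\bibitem[H\"or83]{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[LW60]{LW} P.~Lax and B.~Wendroff, \emph{Systems of conservation laws}, Comm. Pure Appl. Math. \textbf{13} (1960).

\bibitem[LY21]{LY} M.~Luk\'a\v{c}ov\'a-Medvid'ov\'a and Y.~Yuan, \emph{Convergence of first-order finite volume method based on exact Riemann solver for the complete compressible Euler equations}, arXiv:2105.02165.

\bibitem[Mar24]{Mar} S.~Markfelder, \emph{A new convex integration approach for the compressible Euler equations and failure of the local maximal dissipation criterion}, Nonlinearity \textbf{37} (2024).

\bibitem[M\"ul99]{Mul} S.~M\"uller, \emph{A sharp version of Zhang's theorem on truncating sequences of gradients}, Trans. Amer. Math. Soc. \textbf{351} (1999).

\bibitem[SW12]{SW} L.~Sz\'ekelyhidi, Jr. and E.~Wiedemann, \emph{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. \textbf{206} (2012).

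\end{thebibliography}

\end{document}
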